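# The minmod MUSCL scheme converges at the sharp rate 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fully discrete MUSCL–Hancock scheme with the unmodified minmod limiter for $u_t+f(u)_x=0$. For uniformly convex $f$, BV data and a sufficiently small Courant number, we prove that the $L^1$ distance to the entropy solution is $O(h^{2/3}|\log h|^{4/3})$. For linear $f$ we prove the bound $O(h^{2/3}|\log h|^{1/6})$ for every Courant number below one. The exponent $2/3$ is optimal in both cases. For monotone schemes the optimal exponent is $1/2$.

## 1. Introduction

Let $u$ be the entropy solution of $u_t+f(u)_x=0$, $u(\cdot,0)=u_0$. We assume that $u_0$ takes values in a compact interval $\mathcal I$ of positive length, has total variation at most $\Theta$, and is constant on $(-\infty,-R_0)$ and on $(R_0,\infty)$. By finite speed of propagation, the last assumption can be dropped if errors are measured on a bounded interval.

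### The scheme

The cells are $[jh,(j+1)h)$, the time step is $\lambda h$, and $u_j^0$ is the cell average of $u_0$. Omitting the time index $n$, set

$$d_j=u_j-u_{j-1},\qquad s_j=\operatorname{minmod}(d_j,d_{j+1}).$$

Minmod returns the argument of smaller modulus if the signs agree, and $0$ otherwise. The MUSCL–Hancock scheme [15] is

$$u_j^{\rm R}=u_j+\tfrac12(1-\nu_j)s_j,\qquad u_j^{\rm L}=u_j-\tfrac12(1+\nu_j)s_j,$$

$$u_j^{n+1}=u_j-\lambda(g_{j+1}-g_j),\qquad g_j=g(u_{j-1}^{\rm R},u_j^{\rm L}).$$

Here $g$ is the Godunov or the Engquist–Osher flux, and $\nu_j=\lambda f'(\zeta_j)$ for any $\zeta_j$ with $|\zeta_j-u_j|\le|s_j|/2$. This covers the two usual choices, $\nu_j=\lambda f'(u_j)$ and $\nu_js_j=\lambda[f(u_j+s_j/2)-f(u_j-s_j/2)]$.

Let $u_h$ be the piecewise constant numerical solution, and let $\mu=\lambda\max_{\mathcal I}|f'|$ be the Courant number.

### Previous results

Monotone schemes have $L^1$ error $O(h^{1/2})$ for BV data (Kuznetsov [6]). This is optimal for linear fluxes (Tang–Teng [14]) and for nonlinear fluxes (Şabac [13]). Limiter schemes were designed to do better. Modified equations and computations predict the order $2/3$ for second-order schemes at linear discontinuities [1]. The rigorous results are much weaker.

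* For convex fluxes, convergence of MUSCL schemes to the entropy solution was proved by Osher [10], Lions–Souganidis [8], Yang [16] and LeFloch–Liu [7]. The last paper treats a fully discrete scheme with small Courant number and data with locally finitely many extrema, and gives no rate.
* The rate $1/2$ is known for Godunov-type schemes satisfying a one-sided Lipschitz bound (Nessyahu–Tadmor–Tassa [9]). It is also known for a MUSCL scheme with an entropic projection (Bouchut–Bourdarias–Perthame [2]).
* Konyagin–Popov–Trifonov [5] proved $\ell^2$ stability and error estimates for minmod schemes with linear flux. Popov–Trifonov [11] proved one-sided stability and convergence of the Nessyahu–Tadmor scheme for convex fluxes, with an error estimate for monotone data.
* The only rate above $1/2$ that I know for a limiter scheme with nonsmooth data is due to Popov–Trifonov [12]. They obtain order $5/8$ in $L^2$ for linear advection with monotone data.

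### New results

Fix $T>0$. Unless stated otherwise, constants depend only on $f,\mathcal I,\lambda,T,R_0,\Theta$.

**Theorem 1.** There is an absolute constant $c_0>0$ with the following property. If $f\in C^2(\mathcal I)$, $0<\kappa\le f''\le\Lambda$ and $\mu\le c_0\kappa/\Lambda$, then for $h\le1/2$,

$$\sup_{0\le t\le T}\|u_h(t)-u(t)\|_{L^1}\le Ch^{2/3}|\log h|^{4/3}.$$

Shocks, centered rarefactions, sonic points and infinitely many extrema are all allowed.

**Theorem 2.** If $f(u)=au$ and $0<\lambda|a|<1$, the same error is at most $Ch^{2/3}|\log h|^{1/6}$.

**Theorem 3.** In the setting of either theorem there is $c>0$ such that, for every small $h$, some datum satisfies

$$\|u_h(T)-u(T)\|_{L^1}\ge ch^{2/3}.$$

The datum can be taken constant outside $[0,1]$, with total variation and Lipschitz constant at most $1$. For linear $f$, the lower bound also holds for the fixed Heaviside datum.

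I do not know whether the logarithms, or the smallness of $\mu$ in Theorem 1, can be removed. Convexity cannot simply be dropped, as an example in Section 7 shows.

The proof has two main new ingredients. The first is a logarithmic entropy inequality for the *jumps* $d_j$ (Section 3). Its dissipation controls the second differences of the numerical solution, and hence the truncation error. At shocks, however, the truncation error is as large as for a first-order scheme, and Kuznetsov's method gives only $h^{1/2}$. The second ingredient is a stability theorem which shows that shocks absorb this part of the error (Section 5).

## 2. Preliminaries

Rescale $x$ and $t$ so that the mesh size is $1$, and put $N=1/h$, which we may assume large. There are $O(N)$ time steps, and all jumps lie in an interval of length $O(N)$. Sums over $n$ run over these time steps. Physical $L^1$ errors are $h$ times the rescaled ones. We write $a^\pm=\max(\pm a,0)$ and

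$$a_j=f'(u_j),\qquad e_j=s_j-s_{j-1}.$$

In the linear case we assume $a>0$, by reflection.

In the convex case we take $c_0\le1/8$ and extend $f$ to $\mathbb R$ with $\kappa\le f''\le\Lambda$. After translating $u$ and $f$, we have $f(0)=f'(0)=0$. Put $f_+(b)=f(\max(b,0))$ and $f_-(b)=f(\min(b,0))$. The Engquist–Osher and Godunov fluxes are then, respectively,

$$g(b,b')=f_+(b)+f_-(b'),\qquad g(b,b')=\max\{f_+(b),f_-(b')\}.$$

Define

$$F_j=\lambda[g(u_j^{\rm R},u_j^{\rm L})-g_j],\qquad B_j=\lambda[g(u_{j-1}^{\rm R},u_{j-1}^{\rm L})-g_j].$$

Then

$$u_j^{n+1}=u_j-F_j+B_{j+1},\qquad d_j^{n+1}=d_j-F_j-B_j+F_{j-1}+B_{j+1}.\tag{2.1}$$

Both $s_{j-1}$ and $s_j$ lie between $0$ and $d_j$. Hence $u_j^{\rm R}-u_{j-1}^{\rm R}$ and $u_j^{\rm L}-u_{j-1}^{\rm L}$ lie between $0$ and $2d_j$, and these four traces lie in $\mathcal I$ within $2|d_j|$ of $u_j$. Thus $F_j$ and $B_j$ have the sign of $d_j$, and

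$$|F_j|,\ |B_j|\le2\min\{\mu,\ \lambda(|a_j|+2\Lambda|d_j|)\}\,|d_j|.\tag{2.2}$$

For $0\le\alpha\le1$ put

$$F_j^\alpha[d]=\alpha d_j+\tfrac12\alpha(1-\alpha)e_j,\qquad (T_\alpha d)_j=d_j-F_j^\alpha[d]+F_{j-1}^\alpha[d].$$

The quantity $F_j^\alpha[d]$ lies between $0$ and $d_j$, and $\partial_\alpha F_j^\alpha[d]$ lies between $d_j/2$ and $3d_j/2$. Also $(F_j^\alpha[d])^\pm=F_j^\alpha[d^\pm]$. Taylor's formula gives

$$B_j=0,\qquad F_j=F_j^{\lambda a_j}[d]+O(\lambda\Lambda d_j^2)\qquad\text{if }a_j>2\Lambda|d_j|.\tag{2.3}$$

The mirror statement holds if $a_j<-2\Lambda|d_j|$. In the linear case (2.3) is exact.

Let $p_j=d_j^+$ and

$$\tilde p_j=p_j-F_j^+-B_j^++F_{j-1}^++B_{j+1}^+.$$

This is nonnegative, as is its analogue for negative parts, and the difference of the two is $d_j^{n+1}$. Therefore

$$p_j^{n+1}\le\tilde p_j,\qquad \sum_j\tilde p_j=\sum_jp_j,\tag{2.4}$$

and likewise for negative parts. So the total variation does not increase. By (2.1), the values stay in $\mathcal I$. These are Harten's arguments [4].

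## 3. A logarithmic entropy for the jumps

For a positive sequence $z$ put

$$x_j=\Big(1-\frac{z_{j-1}}{z_j}\Big)^+,\qquad y_j=\Big(1-\frac{z_{j+1}}{z_j}\Big)^+,\qquad \theta_j=\frac{|z_j-z_{j-1}|}{\max(z_j,z_{j-1})}.$$

**Lemma 4.** Let $0\le\alpha\le1$, $\beta=1-\alpha$, and

$$Q_j^\alpha=\alpha\log z_j+\tfrac\alpha2\log(1+\beta x_j)-\tfrac\beta2\log(1+\alpha y_j).$$

Then

$$\log(T_\alpha z)_j-\log z_j\ge Q_{j-1}^\alpha-Q_j^\alpha+\tfrac16\alpha\beta\,\theta_j^3.$$

*Proof.* Since $\min(z_j,z_{j+1})-\min(z_{j-1},z_j)=z_j(x_j-y_j)$, we have

$$(T_\alpha z)_j=\beta z_j+\alpha z_{j-1}-\tfrac{\alpha\beta}2z_j(x_j-y_j)+\tfrac{\alpha\beta}2z_{j-1}(x_{j-1}-y_{j-1}).$$

This formula and the claim are unchanged if we reflect the sequence about $j-\frac12$ and exchange $\alpha$ with $\beta$. So we may assume $z_{j-1}\le z_j$. Then $y_{j-1}=0$. With $x=x_j=\theta_j$,

$$\frac{(T_\alpha z)_j}{z_j}=\frac\alpha2(1-x)(1+\beta x_{j-1})+\frac{1+\beta}2\Big(1-\alpha x+\frac{\alpha\beta y_j}{1+\beta}\Big).$$

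The last bracket is at least $(1-\alpha x)(1+\alpha y_j)^{\beta/(1+\beta)}$. The weights $\alpha/2$ and $(1+\beta)/2$ sum to one. Concavity of the logarithm therefore gives

$$\log(T_\alpha z)_j-\log z_j\ge Q^\alpha_{j-1}-Q^\alpha_j+H(x),$$

where

$$H(x)=\tfrac{1+\beta}2\log(1-\alpha x)-\tfrac\alpha2\log(1-x)+\tfrac\alpha2\log(1+\beta x).$$

Finally, $H(0)=0$ and

$$H'(x)=\frac{\alpha\beta(1+\beta)x^2}{2(1-\alpha x)(1-x)(1+\beta x)}\ge\tfrac12\alpha\beta x^2.\qquad\square$$

For $\delta>0$ define

$$\vartheta_j=\frac{|d_j-d_{j-1}|}{\delta+|d_j|+|d_{j-1}|}.$$

**Proposition 5.** In the linear case, $\sum_{n,j}\vartheta_j^3\le C/\delta$ for every $\delta>0$. In the convex case, with $\delta=1/N$,

$$\sum_{n,j}|a_j|\,\vartheta_j^3\le CN\log N.$$

*Proof.* Put $z=1+p/\delta$ and $\tilde z=1+\tilde p/\delta$. The quantity $\vartheta_j$ is at most $\theta_j$ plus its analogue for $d^-$. The two signs are treated identically, so it suffices to prove the bounds for $\theta_j$.

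The sum $\Psi_n=\sum_j[\log(1+p_j/\delta)-p_j/\delta]$ lies in $[-\Theta/\delta,0]$. Its summand is decreasing in $p_j$. By (2.4), $\Psi_{n+1}-\Psi_n\ge\sum_j\log(\tilde z_j/z_j)$. Hence

$$\sum_{n,j}\log(\tilde z_j/z_j)\le\Theta/\delta.\tag{3.1}$$

In the linear case $\tilde z=T_{\lambda a}z$, and summing Lemma 4 finishes the proof.

In the convex case, let $\omega_j=|d_{j-1}|+|d_j|+|d_{j+1}|$ and

$$\alpha_j=\lambda(a_j-C_1\omega_j)^+,\qquad\check\alpha_j=\lambda(-a_j-C_1\omega_j)^+,$$

where $C_1$ is a large multiple of $\Lambda$. At most one of these two numbers is nonzero.

Suppose $\alpha_j>0$. By (2.3) and the bounds on $\partial_\alpha F^\alpha$,

$$B_j=0,\qquad F_{j-1}^+\ge F_{j-1}^{\alpha_j}[p],\qquad F_j^+\le F_j^{\alpha_j}[p]+C\omega_jp_j.$$

Thus $\tilde z_j\ge(T_{\alpha_j}z)_j-C\omega_jz_j$. If $\alpha_j=\check\alpha_j=0$, the same inequality follows from (2.2). Since $\tilde z_j\ge z_j/2$, in both cases

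$$\log\tilde z_j\ge\log(T_{\alpha_j}z)_j-C\omega_j.$$

The case $\check\alpha_j>0$ is the mirror image. Let $\check Q$ be $Q$ with $x_j$ and $y_j$ exchanged, and note that $Q^0=\check Q^0=0$. In all cases Lemma 4 gives

$$\log\frac{\tilde z_j}{z_j}\ge Q_{j-1}^{\alpha_j}-Q_j^{\alpha_j}+\check Q_{j+1}^{\check\alpha_j}-\check Q_j^{\check\alpha_j}+\tfrac17\big(\alpha_j\theta_j^3+\check\alpha_j\theta_{j+1}^3\big)-C\omega_j.$$

We have $|\partial_\alpha Q_j^\alpha|+|\partial_\alpha\check Q_j^\alpha|\le C\log N$, and the sequences $\alpha_j,\check\alpha_j$ have total variation at most $C$. After summation by parts in $j$, the $Q$ and $\check Q$ terms therefore contribute $O(\log N)$ per time step. Also,

$$\alpha_j+\check\alpha_{j-1}\ge\lambda|a_j|-C(\omega_j+\omega_{j-1}),\qquad\theta_j\le1,\qquad\sum_j\omega_j\le3\Theta.$$

Summing over $n$ and using (3.1) proves the claim. $\square$

## 4. Decay of the positive jumps

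The use of $\sum p_j^2$ in place of a one-sided Lipschitz bound comes from [5, 11]. We need a decay estimate for our scheme which includes sonic points.

**Proposition 6.** Under the hypotheses of Theorem 1, $\sum_j(p_j^n)^2\le C/(n+1)$.

*Proof.* We show that

$$\sum_j(p_j^{n+1})^2\le\sum_jp_j^2-\frac{\lambda\kappa}{48}\sum_jp_j^3.\tag{4.1}$$

The proposition follows because $(\sum p_j^2)^2\le\Theta\sum p_j^3$. In this proof all $O(\cdot)$ constants are absolute.

*Step 1: nondecreasing data and the Engquist–Osher flux.* Put $\Delta_j=d_{j+1}-d_j$ and $\mathcal E=\mu\lambda\Lambda\sum d_j^3$. By (2.1), the change in $\sum d_j^2$ is the sum of

$$\Sigma_F=\sum_j\big[2F_j\Delta_j+(F_{j+1}-F_j)^2\big],$$

its mirror image $\Sigma_B$, and cross terms $\pm2F_jB_i$ with $|i-j|\le2$.

If $F_jB_i\ne0$, then $u_{i-1}^{\rm L}<0<u_j^{\rm R}$. In that case $F_j\le2\lambda\Lambda(u_j^{\rm R}-u_{i-1}^{\rm L})d_j$ and $B_i\le2\mu d_i$. So the cross terms total $O(\mathcal E)$.

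Let $r_j=u_j+s_j/2$. In this proof, $\alpha_j$ denotes the mean of $\lambda f_+'$ over $[r_{j-1},r_j]$, or its value there if the interval is a point. Put $\beta_j=1-\alpha_j$. Then $0\le\alpha_j\le\mu$ and $0\le\alpha_{j+1}-\alpha_j=O(\lambda\Lambda(d_j+d_{j+1}))$.

Using $u_j^{\rm R}=r_j-\nu_js_j/2$ and $f_+'f'=(f_+')^2$, we get

$$F_j=\lambda[f_+(u_j^{\rm R})-f_+(u_{j-1}^{\rm R})]=\alpha_j(d_j+\tfrac12\beta_je_j)+O(\mu\lambda\Lambda d_j^2).$$

At a total cost $O(\mathcal E)$ we may drop this remainder and replace $(F_{j+1}-F_j)^2$ by $\alpha_j^2(\Delta_j+\frac12\beta_j(e_{j+1}-e_j))^2$. The $j$th summand of $\Sigma_F$ becomes

$$\alpha_j(d_{j+1}^2-d_j^2)+\alpha_j\beta_j^2(e_j\Delta_j-\Delta_j^2)+\alpha_j^2\beta_j(e_{j+1}\Delta_j-\Delta_j^2)+\tfrac14\alpha_j^2\beta_j^2(e_{j+1}-e_j)^2.$$

Since $e_j=\Delta_{j-1}^+-\Delta_j^-$,

$$\begin{aligned}
e_j\Delta_j-\Delta_j^2&\le\tfrac12\big[(\Delta_{j-1}^+)^2-(\Delta_j^+)^2\big]-\tfrac12(\Delta_j^+-\Delta_{j-1}^+)^2,\\
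e_{j+1}\Delta_j-\Delta_j^2&\le\tfrac12\big[(\Delta_{j+1}^-)^2-(\Delta_j^-)^2\big]-\tfrac12(\Delta_{j+1}^--\Delta_j^-)^2,\\
\tfrac14(e_{j+1}-e_j)^2&\le\tfrac12(\Delta_j^+-\Delta_{j-1}^+)^2+\tfrac12(\Delta_{j+1}^--\Delta_j^-)^2.
\end{aligned}$$

The negative squares in the first two lines absorb the third line, because $\alpha_j^2\beta_j^2\le\min(\alpha_j\beta_j^2,\alpha_j^2\beta_j)$. Summing the remaining terms by parts, and using $\Delta_{j-1}^+\le d_j$, gives

$$\Sigma_F\le-\sum_j(\alpha_j-\alpha_{j-1})\big(d_j^2-\tfrac12(\Delta_{j-1}^+)^2\big)+O(\mathcal E)\le-\tfrac12\sum_j(\alpha_j-\alpha_{j-1})d_j^2+O(\mathcal E).$$

The interval $[r_{j-1},r_j]$ has length at most $3d_j/2$ and contains $[u_j-d_j/2,u_j]$. Moreover, $\alpha_{j-1}\le\lambda f_+'(r_{j-1})$. Hence

$$\alpha_j-\alpha_{j-1}\ge\lambda\kappa d_j/12\qquad\text{if }u_{j-1}+u_j\ge0.$$

The symmetry $(x,u)\mapsto(-x,-u)$ gives the same gain from $\Sigma_B$ at the other indices. So the change in $\sum d_j^2$ is at most $-\frac{\lambda\kappa}{24}\sum d_j^3+O(\mathcal E)$. This proves (4.1) when $c_0$ is small.

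*Step 2: nondecreasing data and the Godunov flux.* The two fluxes differ by $\min(f_+(b),f_-(b'))\le\frac\Lambda2((b-b')^+)^2$. Since $u_{j-1}^{\rm R}-u_j^{\rm L}\le\mu d_j$, changing the flux adds only $O(\mathcal E)$.

*Step 3: general data.* Consider a maximal run of consecutive positive jumps. The slopes vanish in its two end cells. Extending its cell values by constants therefore leaves $F_j$ and $B_j$ unchanged on the run. Thus $\tilde p$ is the sum, over all runs, of the updated jumps of these nondecreasing sequences.

Two runs contribute to the same $\tilde p_j$ only if $d_j\le0$, $F_{j-1}>0$ and $B_{j+1}>0$. Then $s_{j-1}=s_j=0$ and $u_{j-1}>0>u_j$. Since $g\ge0$,

$$F_{j-1}+B_{j+1}\le\lambda f(u_{j-1})+\lambda f(u_j)\le\mu|d_j|.$$

Consequently $d_j^{n+1}\le-(1-5\mu)|d_j|$, so $p_j^{n+1}=0$. By (2.4), summing Steps 1 and 2 over the runs proves (4.1). $\square$

## 5. A stability theorem

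In this section $\kappa\le f''\le\Lambda$. Let $v$ be the Lipschitz function with $v_x=u$, $v_t=-f(u)$ and $v(0,0)=0$.

The next result says that a residual dominated by a quadratic viscosity of von Neumann–Richtmyer type, acting at length $\ell$, causes an error of order $\ell$ up to a logarithm. That part of the residual need not have any regularity.

**Proposition 7.** Let $V$ be Lipschitz on $\mathbb R\times[1,t_*]$, with $V_t$, $U=V_x$ and $V_{xx}$ continuous except at finitely many times. Suppose that $V=v$ for large $|x|$, uniformly in $t$, and that $\operatorname{TV}U(t)+\operatorname{TV}u(t)\le\Theta_1$. Suppose also that

$$G:=V_t+f(V_x)=G_0+G_1,\qquad-A\ell^2(V_{xx}^-)^2\le G_0\le0,$$

where the pointwise variation of $G_1(\cdot,t)$ is at most an integrable function $\rho(t)$. Then

$$\|U(t_*)-u(t_*)\|_1\le\|U(1)-u(1)\|_1+2\int_1^{t_*}\rho\,dt+C(A,\kappa,\Lambda)\,\ell\,\Theta_1(1+\log t_*).$$

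*Proof.* We use the following classical facts [3, Chapter 11]. Let $0<s<t$ and $\varepsilon=t-s$.

* The measure $u_x(t)$ is at most $1/(\kappa t)$. So its positive part $p(\cdot,t)$ is a function bounded by $1/(\kappa t)$.
* The map $y(z)=z-\varepsilon f'(u(z,t))$ is strictly increasing.
* If $u(\cdot,t)$ is continuous at $z$, then $u$ is jointly continuous at $(z,t)$ and at $(y(z),s)$, with equal values at these points.

Put $L=\ell\sqrt{8A/\kappa}$ and $k(x)=e^{-|x|/L}/(2L)$. Define

$$\gamma=L^2k*|u_x|,\qquad W=v-\gamma.$$

Since $L^2k''=k-\delta_0$ and $|u_x|=2p-u_x$,

$$W=k*v-2L^2k*p,\qquad W_{xx}=2p-\gamma/L^2\ge-\gamma/L^2.\tag{5.1}$$

*Step 1: a differential inequality for $W$.* We claim that $\gamma$ is Lipschitz in $t\ge1$, uniformly in $x$, and that at every point

$$DW+f(W_x)\le-\frac{\kappa\gamma^2}{8L^2}+\frac{C\gamma}t,\qquad DW:=\limsup_{s\uparrow t}\frac{W(x,t)-W(x,s)}{t-s},\tag{5.2}$$

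with $C=C(\kappa,\Lambda)$.

Let $X$ be the continuous nondecreasing inverse of $z\mapsto y(z)$. By the third fact above, $X$ pushes $u_x(s)$ forward to $u_x(t)$. It is injective over the continuity points of $u(\cdot,t)$, so there it pushes $p(s)$ forward to $p(t)$.

The preimage of a shock of size $b$ is an interval of length at most $\varepsilon\Lambda b$. This interval carries $p(s)$-mass at most $\varepsilon\Lambda b/(\kappa s)$. Since $|X(y)-y|=O(\varepsilon)$, the Lipschitz bound follows. We also obtain

$$\limsup_{s\uparrow t}\frac{k*p(s)-k*p(t)}\varepsilon\le k'*(f'(u)p)+\frac\Lambda{\kappa t}\,k*|u_x|.$$

Fix $(x,t)$ and put

$$w=W_x=k*u-2L^2k'*p,\qquad Z^2=\int k(x-z)(u(z,t)-w)^2\,dz.$$

Convexity gives $k*f(u)\ge f(w)+2L^2f'(w)\,k'*p+\kappa Z^2/2$. Therefore

$$DW+f(w)\le-\tfrac\kappa2Z^2+2L^2\int k'(x-z)\big(f'(u)-f'(w)\big)p\,dz+\frac{2\Lambda\gamma}{\kappa t}.$$

We have $|k'|=k/L$ and $L^2k*p^2\le\gamma/(\kappa t)$. By Cauchy–Schwarz, the middle term is at most

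$$2\Lambda Z\sqrt{\gamma/(\kappa t)}\le\kappa Z^2/4+C\gamma/t.$$

Finally, $|Lk*u_x|=|Lk'*(u-w)|\le Z$. Hence $\gamma/L\le Z+2Lk*p$, and so $\gamma^2/L^2\le2Z^2+8\gamma/(\kappa t)$. This proves (5.2).

*Step 2: a penalized variation.* Let $E=V-v$. Choose $q$ so that $q$ consecutive cells of the lattice $L\mathbb Z$ cover the support of $E$ at all times. Define

$$\Phi(t)=\max\sum_i\big[E(\eta_i,t)-E(\xi_i,t)-\gamma(\xi_i,t)\big].$$

The maximum is over families of at most $q$ pairs with

$$-\infty\le\xi_1\le\eta_1\le\xi_2\le\eta_2\le\dots\le+\infty,$$

where $E=\gamma=0$ at $\pm\infty$. It is attained by compactness, and $\Phi$ is Lipschitz.

For any maximizing family,

$$\tfrac12\|E_x\|_1-3L\Theta_1\le\Phi\le\tfrac12\|E_x\|_1-\sum_i\gamma(\xi_i).\tag{5.3}$$

The upper bound holds because $\int E_x^+=\frac12\|E_x\|_1$. For the lower bound, use as a competitor the lattice cells across which $E$ has a positive increment. On each cell, $(\int E_x)^+\ge\int E_x^+-L\operatorname{osc}E_x$. In addition, $\sum_{x\in L\mathbb Z}\gamma(x)\le2L\Theta_1$.

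In particular, (5.3) gives

$$\sum_i\gamma(\xi_i)\le3L\Theta_1.\tag{5.4}$$

*Step 3: the derivative of $\Phi$.* Fix a nonexceptional time at which $\Phi$ is differentiable. Choose a maximizing family with the fewest pairs. Its points are distinct, since otherwise a pair could be deleted or two pairs merged. So each finite $\eta_i$ is a local maximum of $V-v$, and each finite $\xi_i$ is a local minimum of $V-W$.

At $\eta_i$ we have $u(\eta_i-)\le U\le u(\eta_i+)$. Since $u$ has no upward jumps, it is continuous there and equals $U$. Thus $E_t=G\le G_1$ at $\eta_i$.

At $\xi_i$, (5.1) gives $U=W_x$ and $V_{xx}\ge-\gamma/L^2$. By the choice of $L$, it follows that $-G_0\le\kappa\gamma^2/(8L^2)$. Hence (5.2) yields

$$DW-V_t\le-G_1+C\gamma/t\qquad\text{at }\xi_i.$$

Points at infinity contribute nothing, and $G_1$ vanishes for large $|x|$. Use the same family as a competitor at times $s<t$. With (5.4) we obtain

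$$\Phi'(t)\le\sum_i\big[G_1(\eta_i)-G_1(\xi_i)\big]+\frac Ct\sum_i\gamma(\xi_i)\le\rho(t)+\frac{CL\Theta_1}t.$$

Integrate in time and apply (5.3). $\square$

## 6. Proofs of the upper bounds

### 6.1 A smooth approximation and its residual

Let $v_j^0=v(j,0)$ and $v_j^{n+1}=v_j^n-\lambda g_j^n$, so that $v_{j+1}^n-v_j^n=u_j^n$. Put $\bar f_j=\frac12(f(u_{j-1})+f(u_j))$. For $t=(n+r)\lambda$ with $0\le r\le1$, define

$$v_j(t)=v_j^n-r\lambda\bar f_j-r^2\lambda(g_j-\bar f_j),\qquad u_j(t)=v_{j+1}(t)-v_j(t).$$

Define $d_j(t)$ and $\bar f_j(t)$ from $u_j(t)$. Quantities without the argument $t$ refer to level $n$. Since $g_j-\bar f_j=O(|d_j|)$,

$$|u_j(t)-u_j|\le C(|d_j|+|d_{j+1}|).\tag{6.1}$$

We claim that $R_j:=\dot v_j(t)+\bar f_j(t)$ satisfies

$$|R_j|\le C\tau_j,\qquad\tau_j:=\sum_{|i-j|\le2}\big(|a_i||d_i-d_{i-1}|+d_i^2\big).\tag{6.2}$$

In the linear case the terms $d_i^2$ can be omitted.

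To prove this, first note that

$$g_i-\bar f_i=-\tfrac\lambda2a_j^2d_j+O(\tau_j)\qquad\text{for }|i-j|\le1.$$

If $|a_i|\le2\Lambda|d_i|$, both sides are $O(\tau_j)$. Otherwise $g_i$ is $f$ evaluated at the upwind trace. We then use Taylor's formula with $|s_{i-1}-d_i|\le|d_i-d_{i-1}|$ or $|s_i-d_i|\le|d_{i+1}-d_i|$.

It follows that $u_i(t)-u_i=-r\lambda a_jd_j+O(\tau_j)$ for $i=j-1,j$. Hence $\bar f_j(t)-\bar f_j=-r\lambda a_j^2d_j+O(\tau_j)$. The leading terms cancel in $R_j=\bar f_j(t)-\bar f_j-2r(g_j-\bar f_j)$, which proves (6.2).

Let $\hat v$ and $\hat R$ be the piecewise linear interpolants in $x$ of $v_j(t)$ and $R_j$. Then $\hat u=\hat v_x$ equals $u_j(t)$ on $(j,j+1)$. For $10\le\ell\le N$ put

$$K(x)=(\ell-|x|)^+/\ell^2,\qquad V=K*\hat v,\qquad U=V_x.$$

Then $V=v$ for large $|x|$, and

$$\operatorname{TV}U\le C,\qquad\|U-u_h\|_1\le C\ell,\qquad\|u_h(t)-u(t)\|_1\le C\quad(0\le t\le1).\tag{6.3}$$

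The residual is

$$G=V_t+f(U)=\mathcal R-J,\qquad J=K*f(\hat u)-f(U),$$

where

$$\mathcal R=K*\hat R+\sum_j\big[f(u_j(t))-f(u_{j-1}(t))\big](K*\varphi)(\cdot-j)\tag{6.4}$$

and $\varphi(x)=\frac12\operatorname{sgn}(x)(1-|x|)^+$. The function $\varphi$ has a compactly supported primitive, and $\operatorname{TV}K'=4/\ell^2$. Therefore

$$\|K*\varphi\|_\infty+\operatorname{TV}(K*\varphi)\le C/\ell^2.\tag{6.5}$$

### 6.2 Proof of Theorem 2

Let $w_j=|d_j|+|d_{j-1}|$. Multiply the first bound of Proposition 5 by $\delta$, and sum over dyadic $\delta\in[\frac12N^{-2},\Theta]$. For each $(n,j)$ with $w_j\ge N^{-2}$, keep one term with $w_j/2\le\delta\le w_j$. This gives

$$\sum_{n,j:\ w_j\ge N^{-2}}\frac{|d_j-d_{j-1}|^3}{w_j^2}\le C\log N.$$

The other indices contribute $O(1)$ to $\sum_{n,j}|d_j-d_{j-1}|$, and $\sum_{n,j}w_j\le CN$. By Hölder's inequality,

$$\sum_{n,j}|d_j-d_{j-1}|\le CN^{2/3}(\log N)^{1/3}.$$

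Here $J=0$ and $U_t+aU_x=\mathcal R_x$. By (6.2)–(6.5),

$$\|u_h(t)-u(t)\|_1\le C\ell+\int_0^t\operatorname{TV}\mathcal R\le C\Big(\ell+\frac{N^{2/3}(\log N)^{1/3}}\ell+\frac N{\ell^2}\Big).$$

Take $\ell=N^{1/3}(\log N)^{1/6}$ and multiply by $h$. $\square$

### 6.3 Proof of Theorem 1

Take $\delta=1/N$ and $\ell=(N\log N)^{1/3}$. Fix a time in step $n$, and partition $\mathbb R$ into intervals $I$ of length $\ell$. With sums over the indices $j$ at distance at most $2\ell$ from $I$, put

$$S=\sum|d_j|,\qquad P=\sum p_j,\qquad D=\sum|a_j|\vartheta_j^3,$$

$$m^2=\frac{D+S}{\ell^2}+\ell^2\delta^2,\qquad M=P^2+m^2\log\ell.$$

If $S=0$, then $G=0$ on $I$. We discard these intervals, and $O(N/\ell)$ remain. Note that $S/\ell\le Cm$ and $\delta/\ell\le m^2$.

For $x\in\bar I$ write $K_j=K(x-j)$ and

$$\sigma(x)=\ell\sum_jK_j|d_j|,\qquad Y(x)=\sum_jK_j\big(|a_j||d_j-d_{j-1}|+d_j^2\big).$$

We repeatedly use $|K_{j+1}-K_j|\le\ell^{-2}$ to shift indices.

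*Step 1: the truncation error.* We claim that

$$Y\le Cm(\sigma+m).\tag{6.6}$$

Put $w_j=\delta+|d_j|+|d_{j-1}|$. Then

$$\sum K_jd_j^2\le S\sigma/\ell\le Cm\sigma,\qquad\sum K_jw_j\le C(\sigma+m)/\ell.$$

Bound the maximum of $K_j|a_j|w_j$ by its total variation in $j$. Since $|a_j-a_{j-1}|\le\Lambda|d_j|$, this gives

$$\max_jK_j|a_j|w_j\le C(Y+S/\ell^2+\delta/\ell)\le C(Y+m^2).$$

By Hölder's inequality and the boundedness of $a_j$,

$$\sum K_j|a_j|w_j\vartheta_j\le CD^{1/3}\big(\max_jK_j|a_j|w_j\big)^{1/3}\Big(\sum K_jw_j\Big)^{2/3}.$$

As $D\le\ell^2m^2$, we conclude that

$$Y\le C(Y+m^2)^{1/3}\big(m(\sigma+m)\big)^{2/3}+Cm\sigma.$$

Young's inequality gives (6.6).

*Step 2: curvature and the Jensen gap.* We claim that

$$|\ell V_{xx}+\sigma|\le C(P+m),\qquad\sqrt J\le C(\sigma+m),\qquad\sigma\le C\big(\sqrt{J\log\ell}+P+m\big).\tag{6.7}$$

By (6.1) and summation by parts,

$$V_{xx}=\sum K_jd_j(t)=\sum K_jd_j+O(S/\ell^2).$$

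Since $d_j=2p_j-|d_j|$, the first bound follows.

The quantity $J$ is comparable to the variance of $\hat u$ under the probability density $K(x-\cdot)$. Under this density, the standard deviation of $\mathbf 1_{(j,\infty)}$ is at most $\ell K_j$. Hence $\sqrt J\le C\ell\sum K_j|d_j(t)|$, and (6.1) gives the second bound.

For the third, write

$$\ell V_{xx}=\ell\int K'(x-y)\big(\hat u(y)-U(x)\big)\,dy.$$

The region $|x-y|>\ell-1$ contributes $O(S/\ell)$. On the remaining region, $\int(K')^2/K=2\ell^{-2}\log\ell$. Cauchy–Schwarz gives $|\ell V_{xx}|\le C(\sqrt{J\log\ell}+m)$. Combining this with the first bound completes (6.7).

From (6.2) and (6.4)–(6.7) we obtain

$$|\mathcal R|\le C(Y+m^2)\le C(\sqrt{JM}+M)\qquad\text{on }\bar I.\tag{6.8}$$

*Step 3: splitting the residual.* Fix a large constant $A_0$. Where $J>A_0M$, (6.8) gives $|\mathcal R|\le J$, and the first two bounds of (6.7) give $-\ell V_{xx}\ge c\sqrt J$. At such points, for a constant $A$,

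$$-A\ell^2(V_{xx}^-)^2\le G\le0.\tag{6.9}$$

Let $I'$ be the convex hull of $\{x\in\bar I:J\le A_0M\}$. If $I'=[x_1,x_2]$ is nonempty, we claim that

$$\sup_{I'}|G|+\operatorname{TV}(G;I')\le CM.\tag{6.10}$$

Put $\bar K(y)=K(x_1-y)+K(x_2-y)$. Because $x_2-x_1\le\ell$, inspection of the hat function shows that $\int_{x_1}^{x_2}|K'(x-y)|\,dx\le\bar K(y)$. Thus, for every bounded $\psi$,

$$\operatorname{TV}(K*\psi;I')\le\int\bar K|\psi|.\tag{6.11}$$

Apply this to $\hat R$, and use (6.5) and the bound (6.8) at $x_1$ and $x_2$. This proves (6.10) with $\mathcal R$ in place of $G$.

To treat $J$, note that the variances at $x_1$ and $x_2$ are $O(M)$, and that

$$\int\min\{K(x_1-y),K(x_2-y)\}\,dy\ge1/4.$$

Hence $|U(x_1)-U(x_2)|^2\le CM$. With $b=U(x_1)$, it follows that $\int\bar K(\hat u-b)^2\le CM$.

Let $f_b(z)=f(z)-f(b)-f'(b)(z-b)$, so that $J=K*f_b(\hat u)-f_b(U)$. By (6.11), the first term has variation $O(M)$ on $I'$, and $U$ has variation $O(\sqrt M)$ there. So $f_b(U)$ also has variation $O(M)$. This proves (6.10).

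Let $G_1=G$ on each set $I\cap I'$, and $G_1=0$ elsewhere. Then $G_0=G-G_1$ satisfies the bounds (6.9) everywhere, and $G_1$ has pointwise variation at most $\rho=C\sum_IM$.

*Step 4: summation.* By Cauchy–Schwarz and Proposition 6,

$$\sum_{n,I}P^2\le C\ell\sum_{n,j}p_j^2\le C\ell\log N.$$

By Proposition 5,

$$\sum_{n,I}m^2\le C\frac{N\log N}{\ell^2}+C\frac{N^2}\ell\,\ell^2\delta^2\le C\ell.$$

Hence $\int\rho\,dt\le C\ell\log N$. Proposition 7 and (6.3) give, for all $t\le TN$,

$$\|u_h(t)-u(t)\|_1\le C\ell\log N=CN^{1/3}(\log N)^{4/3}.$$

Multiplying by $h$ proves Theorem 1. $\square$

## 7. Sharpness

**Proof of Theorem 3.** Choose $\bar u$ in the interior of $\mathcal I$ with $f'(\bar u)\ne0$. By symmetry we may assume $f'(\bar u)>0$. In the original variables, take

$$u_0(x)=\bar u+\eta\varepsilon\sin(x/\varepsilon)\,\mathbf 1_{[0,1]}(x).$$

Here $\eta$ is a small fixed constant, $\varepsilon$ is small, and $1/(2\pi\varepsilon)$ is an integer.

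Put $\alpha_j=\lambda a_j$ and $\beta_j=1-\alpha_j$. These stay in a fixed compact subset of $(0,1)$, and

$$\lambda g_j=\lambda f(u_{j-1})+\tfrac12\alpha_j\beta_js_{j-1}+O(d_j^2).$$

In one step, $\sum(u_j-\bar u)^2$ changes by $2\lambda\sum g_jd_j+\sum F_j^2$. Use (2.3) and $\sum_j\int_{u_{j-1}}^{u_j}f=0$. The change then equals $-\mathcal D+O(\sum|d_j|^3)$, where

$$\mathcal D=\sum_j\alpha_j\beta_j\Big[\beta_jd_j(d_j-s_{j-1})+\alpha_jd_j(d_j-s_j)-\tfrac14\alpha_j\beta_je_j^2\Big].$$

Since $e_j^2\le d_j(d_j-s_{j-1})+d_j(d_j-s_j)$, we have $\mathcal D\ge c\sum d_j(d_j-s_{j-1})$.

Split the nonzero jumps into maximal runs of one sign. Let run $i$ have $l_i$ terms, variation $b_i\le2\eta\varepsilon$, and largest jump size $m_i$. On this run,

$$\sum d_j(d_j-s_{j-1})\ge\tfrac12\sum(d_j^2-s_{j-1}^2)\ge\tfrac12m_i^2,\qquad\sum|d_j|^3\le\eta m_i^2.$$

For small $\eta$, the decrease of $\sum(u_j-\bar u)^2$ in one step is therefore at least

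$$c\sum_im_i^2\ge\frac c{2\eta\varepsilon}\sum_i\frac{b_i^3}{l_i^2}\ge\frac c{2\eta\varepsilon}\frac{(\sum b_i)^3}{(\sum l_i)^2}\ge\frac{c'h^2}{\eta\varepsilon}\big(\operatorname{TV}u_h(T)\big)^3.$$

Initially the sum is at most $C\eta^2\varepsilon^2/h$, and the number of steps is comparable to $1/h$. Thus

$$\operatorname{TV}u_h(T)\le C_2\,\eta\varepsilon h^{-2/3}.$$

For small $\eta$, the exact characteristic map $y\mapsto y+Tf'(u_0(y))$ has derivative in $[\frac12,\frac32]$. It maps each period of the sine onto an interval of length $2\pi\varepsilon$. On that interval, $u(T)$ has $L^1$ distance at least $2\eta\varepsilon^2$ from every constant. Summing over the periods gives

$$\|u_h(T)-u(T)\|_1\ge\frac{\eta\varepsilon}\pi-2\pi\varepsilon\operatorname{TV}u_h(T)\ge\eta\varepsilon\Big(\frac1\pi-2\pi C_2\,\varepsilon h^{-2/3}\Big).$$

Choosing $\varepsilon$ comparable to a small multiple of $h^{2/3}$ proves the first assertion.

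For linear $f$ and the Heaviside datum, let $H_n=\sum_ju_j(1-u_j)$ and $m=\max_jd_j$. The same summation by parts gives $H_{n+1}-H_n=\mathcal D\ge cm^2$. The trapezoidal rule for $\int_0^1z(1-z)\,dz$ with nodes $u_j$ gives

$$mH_n\ge\tfrac16\Big(1-\sum d_j^3\Big)\ge\tfrac16(1-m).$$

So $m\ge1/(1+6H_n)$, and hence $(1+H_n)^3\ge cn$. The exact solution takes only the values $0$ and $1$. The error at time $T$ is therefore at least $hH_n\ge ch^{2/3}$. $\square$

**Failure for a nonconvex flux.** Let $f(u)=u^2/(1+16u^4)$ and $u_0=\operatorname{sgn}(x-\frac12)$, and let $1/h$ be an odd integer. The cell values are $\dots,-1,-1,0,1,1,\dots$. With either usual choice of $\nu_j$, the two nontrivial interface pairs are $(-1,-\frac12)$ and $(\frac12,1)$.

The flux increases on $[-1,-\frac12]$ and decreases on $[\frac12,1]$. So every numerical flux equals $f(1)$, and $u_h$ is stationary for every $\lambda$. Its limit $u_0$ violates Oleinik's entropy condition, because $f(0)<f(\pm1)$. Thus the scheme need not converge to the entropy solution for a general smooth flux.
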